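\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\hs}[1]{\lVert #1\rVert_{\mathrm{HS}}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Hard edge universality classes of random Gram matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting joint law of the smallest nonzero eigenvalues of a random Gram matrix $XX^*$. The entries of $X$ are independent, centered, real or complex, and have uniformly integrable second moments. The variance profile is general and may contain an arbitrary pattern of $N\times N$ zero blocks. For fully indecomposable patterns the limit is the Bessel process. In general, the eigenvalues at a hard edge are of order $N^{-L-1}$, where $L$ is the number of vertices on a longest path in a graph attached to the pattern, and their limit is given by an explicit random Hilbert--Schmidt operator. It coincides with the hard edge of a product of square Ginibre matrices exactly when the longest path is unique. The other patterns give new universality classes, which can depend on continuous parameters.
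\end{abstract}

\noindent\emph{Keywords:} Smallest singular value, hard edge, general variance profile, Bessel kernel, Meijer $G$-kernel\\
\textbf{AMS Subject Classification:} 60B20, 15B52

\section{Introduction}

The smallest singular value of a square random matrix $X$ governs the stability of the linear system $Xv=b$. For Gaussian entries of equal variance, its limiting distribution was found by Edelman \cite{Ed}. The small eigenvalues of $XX^*$ then converge jointly to the \emph{Bessel process} \cite{Fo,RR}, which is the counterpart at the \emph{hard edge} zero of the sine process in the bulk and the Airy process at a soft edge. Tao and Vu \cite{TV} proved that this limit is universal for entries of equal variance with sufficiently many moments.

When the variances $s_{ij}=\E|x_{ij}|^2$ are allowed to differ, $XX^*$ is called a \emph{random Gram matrix}. Its eigenvalue density is described by the solution $m$ of the Dyson equation \cite{HLN,AEK}
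\begin{equation}\label{dyson}
 z=S\frac1{1+S^tm}-\frac1m,\qquad S=(s_{ij}).
\end{equation}
Alt, Erd\H os and Kr\"uger \cite{AEK} proved the optimal bulk local law for these matrices. They showed that a square, block fully indecomposable profile produces a hard edge with an inverse square root singularity, and that a properly rectangular profile bounded from below produces a gap above zero. They left local spectral universality open. Under suitable assumptions on $S$, the singularities of the density away from zero were later classified in \cite{Al}, and the Tracy--Widom law at the upper edge was proved in \cite{DY}.

At zero the picture is richer, because vanishing blocks in $S$ can strengthen the singularity. Kr\"uger and Renfrew \cite{KR} computed its exponent for Hermitian block matrices in terms of the longest chain in an order relation derived from the zero pattern; see also \cite{Ko}. These results concern the global density. On the scale of single eigenvalues, Ebke and Kr\"uger \cite{EK} found the limiting one-point functions for Gaussian Hermitian matrices with at most $3\times3$ blocks and constant variance in each block. In those cases the limit depends only on the zero pattern. The Hermitization of a Gram matrix with a strengthened singularity needs at least $4\times4$ blocks.

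In this paper we find the hard edge statistics of random Gram matrices for every pattern of zero blocks. The entries may be discrete, no moment beyond the second is needed, and the variances may vary arbitrarily between two constants inside the nonzero blocks. We first prove Bessel universality for a class of profiles that contains the hard edge case of \cite{AEK} (Theorem~\ref{thm:bessel}). For a general pattern, square or rectangular, each fully indecomposable component contributes an independent Bessel process. These processes are coupled by infinite Gaussian matrices along the longest paths of a directed graph (Theorem~\ref{thm:main}). If the longest path is unique, the limit is the hard edge process of a product of Ginibre matrices, which in the complex case has the Meijer $G$-kernel of Kuijlaars and Zhang \cite{KZ}. Otherwise it is a different process, which we characterize by finite-dimensional integrals (Theorem~\ref{thm:limit}). In particular, neither the exponent of the singularity nor even the zero pattern determines the limiting process up to scale.

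We mention some further related work. Dyson Brownian motion has been used to treat the least singular value of sparse matrices \cite{CL} and to obtain rates of convergence \cite{Wa}. Lower bounds on the least singular value of inhomogeneous matrices were proved in \cite{RZ,Co,LTV}. Complex Gaussian matrices with a staircase of zeros and otherwise equal variances are exactly solvable \cite{AMW}. Our results concern convergence in distribution and give no rate. We do not treat Hermitian patterns that are not bipartite.

There are two obstacles to using the existing methods. Dyson Brownian motion adds noise to all entries, and so destroys the zero blocks. The method of \cite{TV} deletes $k$ columns of $X$ and projects them onto the orthogonal complement of the remaining ones. For unequal variances, the covariances of these projections depend on the position of a random $k$-dimensional subspace, which is information on the scale of single eigenvalues.

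We obtain this information from a macroscopic operator inequality. The Barrier lemma (Lemma~\ref{lem:barrier}) says that the right-hand side of \eqref{dyson}, evaluated at \emph{any} positive trial vector $m$ of order one, is essentially a lower bound for $XX^*$. Varying $m$ fixes the mass profile of every approximate null vector of $X^*$. The inequality fails only with exponentially small probability, which also lets us dispense with small ball estimates. Its proof adapts the barrier method of Batson, Spielman and Srivastava \cite{BSS}, which was applied to random matrices in \cite{SV} and made sharp for isotropic samples in \cite{CT}. Here the barrier moves in a different direction at each step. The sampling of the inverse is taken from \cite{TV}, and the use of distances between columns to prove invertibility follows \cite{RV}.

\paragraph{Notation}
Operations on vectors are componentwise, and vectors are identified with diagonal matrices. We write $\avg f$ for the average of the components of $f$ and $1_J$ for the indicator of a set $J$. The Euclidean and operator norms are $\norm\cdot$. The Hilbert--Schmidt norm $\hs\cdot$ and the trace are not normalized. Inequalities between Hermitian matrices are meant as quadratic forms. Convergence in distribution is denoted by $\Rightarrow$; for sequences it refers to finite-dimensional marginals unless stated otherwise. We write $o_\P(1)$ for a quantity tending to zero in probability. All bases and singular value decompositions are chosen measurably.

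\section{Main results}

Let $X=(x_{ij})$ be a $p\times n$ random matrix with variance matrix $S=(s_{ij})$. Throughout, $n\to\infty$ and $p/n$ stays between two positive constants.

\medskip\noindent\textbf{Assumptions:}
\begin{enumerate}[(A)]
\item The entries are independent and centered. They are either real ($\beta=1$), or complex with $\E x_{ij}^2=0$ ($\beta=2$).
\item The variables $n|x_{ij}|^2$ are \emph{uniformly integrable}: there is a function $\psi$ with $\psi(t)\to0$ as $t\to\infty$ such that $\E\, n|x_{ij}|^2\mathbf 1(n|x_{ij}|^2>t)\le\psi(t)$ for all $n,i,j,t$.
\end{enumerate}
Condition (B) implies $s_{ij}\le C/n$. Given this bound, it holds whenever $x_{ij}=\sqrt{s_{ij}}\,\chi_{ij}$ with identically distributed $\chi_{ij}$ of variance one. The data in our assumptions that do not depend on $n$ are called \emph{model parameters}. Constants $c,C>0$, and those implicit in $\lesssim$ and $\sim$, may depend on them.

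Let $G_k$ be a $k\times k$ Ginibre matrix, that is, a matrix of independent standard real or complex Gaussians according to $\beta$. The increasingly ordered eigenvalues of $kG_kG_k^*$ converge in distribution to the \emph{Bessel process} $0<\xi_1<\xi_2<\cdots$, see \cite{Fo,RR}. By \cite{Ed}, $\P(\xi_1>t)$ equals $e^{-t/2-\sqrt t}$ for $\beta=1$ and $e^{-t}$ for $\beta=2$. We denote the \emph{nonzero} eigenvalues of $XX^*$ by $\lambda_1\le\lambda_2\le\cdots$.

Our first result needs no block structure and no lower bound on individual variances.
\begin{enumerate}
\item[(C)] We have $p=n$, and there are $\varphi>0$ and vectors $r,q\in[\varphi,\varphi^{-1}]^n$ such that the matrix $(r_is_{ij}q_j)$ is doubly stochastic and its second largest singular value is at most $1-\varphi$.
\end{enumerate}

\begin{thm}[Bessel universality]\label{thm:bessel}
Under (A), (B) and (C), the matrix $X$ is invertible with probability tending to one, and
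\[ \big(n^2\avg r\avg q\,\lambda_\alpha\big)_{\alpha\ge1}\Rightarrow(\xi_\alpha)_{\alpha\ge1}. \]
\end{thm}

Condition (C) holds for the square, block fully indecomposable profiles of \cite{AEK}. The vectors $r,q$ are constructed in Section 3.5 there, and the bound on the second singular value follows as in Section~\ref{sec:dyson} below.

\subsection{The limiting processes}

\begin{defi}[Weighted layered graph]
A \textbf{layered graph} is a finite directed graph on a nonempty disjoint union $\cV=\cV_1\cup\dots\cup\cV_L$ in which every edge leads from some $\cV_l$ to $\cV_{l+1}$, and every vertex lies on a path from $\cV_1$ to $\cV_L$. Its \textbf{weights} are positive numbers $w_{ab}$ for the edges $a\to b$, $w_{oa}$ for $a\in\cV_1$, and $w_{ao}$ for $a\in\cV_L$. Here $o$ is an auxiliary symbol.
\end{defi}

The operator $D=\diag(\xi_\alpha^{-1/2})$ on $\ell^2(\N)$ is almost surely Hilbert--Schmidt (Lemma~\ref{lem:gauss}). Attach a copy $D_a$ of $D$ to each vertex and an $\N\times\N$ standard Gaussian matrix $\Gamma_{ab}$ to each edge, all independent. We define $T\colon\ell^2(\cV_L\times\N)\to\ell^2(\cV_1\times\N)$ through its blocks
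\begin{equation}\label{T}
 T_{ab}=\sum_{a=a_1\to\dots\to a_L=b}\big(w_{oa_1}w_{a_1a_2}\cdots w_{a_Lo}\big)^{1/2}\,
 D_{a_1}\Gamma_{a_1a_2}D_{a_2}\cdots\Gamma_{a_{L-1}a_L}D_{a_L}.
\end{equation}
More precisely, let $T^{(k)}$ be this expression with each $D_a$ cut off after its first $k$ entries. Since $\E\hs{P\Gamma Q}^2=\hs P^2\hs Q^2$ for deterministic $P,Q$, the operators $T^{(k)}$ converge in probability in the Hilbert--Schmidt norm, and $T$ is their limit. We write the nonzero eigenvalues of $T^*T$ as $1/\zeta_1\ge1/\zeta_2\ge\cdots$ and call $\zeta=(\zeta_\alpha)$ the \emph{hard edge process} of the weighted graph.

To describe its law, fix $k$ and let $\Omega_a$, $a\in\cV$, be independent copies of $G_kG_k^*$. Starting from the last layer, define positive definite $k\times k$ matrices by
\begin{equation}\label{polymer}
 z_a=h_a^{1/2}\Omega_a^{-1}h_a^{1/2},\qquad
 h_a=\begin{cases}w_{ao}\,\mathrm{Id},&a\in\cV_L,\\ \sum_{b:a\to b}w_{ab}z_b,&a\notin\cV_L,\end{cases}
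 \qquad \cZ_k=\sum_{a\in\cV_1}w_{oa}z_a.
\end{equation}
For $k=1$, this is the partition function of a directed polymer with inverse gamma weights as in \cite{Se}. Matrix versions of such polymers appear in \cite{ABO}.

\begin{thm}[The universality classes]\label{thm:limit}
For every weighted layered graph, the following hold.
\begin{enumerate}[(i)]
\item The operator $T$ has infinite rank almost surely. The law of $\zeta$ is characterized by
\begin{equation}\label{laplace}
 \E\prod_{l=1}^k\prod_{\alpha\ge1}\Big(1+\frac{t_l}{\zeta_\alpha}\Big)^{-\beta/2}
 =\E\exp\Big(-\frac\beta2\tr\diag(t_1,\dots,t_k)\cZ_k\Big),\qquad k\in\N,\ t_l\ge0.
\end{equation}
\item There is $\gamma>0$ such that, as $t\to\infty$,
\begin{equation}\label{asym}
 \log\E\prod_{\alpha\ge1}\Big(1+\frac t{\zeta_\alpha}\Big)^{-1}=-\gamma\,t^{1/(L+1)}+\frac{|\cV|}{2(L+1)}\log t+O(1).
\end{equation}
Thus the law of $\zeta$, even up to a constant factor, determines $L$ and $|\cV|$.
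\item Let $\xi^{(L)}$ be the limit of the eigenvalues of $kP_kP_k^*$, where $P_k$ is a product of $L$ independent copies of $G_k$. If the graph is a single path and $\bar w$ is the product of its weights, then $\bar w\zeta$ has the law of $\xi^{(L)}$. Otherwise no multiple of $\zeta$ has the law of $\xi^{(L')}$ for any $L'$.
\item Let $\beta=2$. Consider the graph with edges $1\to2$ and $1\to3$, with $w_{13}=\theta$ and all other weights equal to one. Different values of $\theta\in(0,1]$ give different laws, even up to a constant factor.
\end{enumerate}
\end{thm}

For $\beta=2$, Kuijlaars and Zhang \cite{KZ} proved that $\xi^{(L)}$ is determinantal with the Meijer $G$-kernel
\[ K_L(x,y)=\int_0^1G^{1,0}_{0,L+1}\Big({-\atop0,\dots,0}\Big|\,ux\Big)\,G^{L,0}_{0,L+1}\Big({-\atop0,\dots,0}\Big|\,uy\Big)\,\mathrm du. \]

\subsection{Gram matrices with zero blocks}

We fix a nonzero \emph{pattern} $Z\in\{0,1\}^{K\times K'}$ and replace (C) by the following condition.
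\begin{enumerate}
\item[(D)] The matrix $X$ consists of $K\times K'$ blocks of size $N\times N$. We have $s_{ij}=0$ in the blocks where $Z$ is zero, and $s_{ij}\ge\varphi/N$ in the others, for some $\varphi>0$.
\end{enumerate}

A row and a column of a matrix are \emph{neighbors} if their common entry is nonzero. A nonzero square matrix is \emph{fully indecomposable} if every nonempty proper subset of its columns has more neighbors than elements. By the Dulmage--Mendelsohn decomposition \cite{DM,PF}, the rows and columns of $Z$ can be permuted so that
\begin{equation}\label{DM}
 Z=\begin{pmatrix}Z_{\rm h}&Z_{\rm hs}&Z_{\rm hv}\\0&Z_{\rm s}&Z_{\rm sv}\\0&0&Z_{\rm v}\end{pmatrix}.
\end{equation}
Here every nonempty set of rows of $Z_{\rm h}$ has more neighbors in $Z_{\rm h}$ than elements, and the same holds for the columns of $Z_{\rm v}$. The \emph{square part} $Z_{\rm s}=(Z_{ab})$ is block upper triangular with fully indecomposable diagonal blocks $Z_{aa}$. Each of the three parts may have no rows or no columns. We use the same subscripts for the corresponding parts of $X$ and $S$. The sets of rows and columns of $X_{aa}$ are $I_a$ and $J_a$, and their size is $n_a$.

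Draw an edge $a\to b$ if $a\ne b$ and $Z_{ab}\ne0$. Let $L$ be the largest number of vertices on a directed path, with $L=0$ if the square part is empty. A vertex has the same position on all longest paths through it, since otherwise two of them could be spliced into a longer one. For $L\ge1$, the union of the longest paths is therefore a layered graph, the \emph{critical graph} of $Z$. Its weights come from the forms that \eqref{dyson} takes at $z=0$.

\begin{pro}\label{pro:dyson}
Assume (B) and (D). The equations
\begin{gather}
 \frac1r=S_{aa}q\ \text{ on }I_a,\qquad \frac1q=S_{aa}^tr\ \text{ on }J_a,\qquad \sum_{i\in I_a}r_i=\sum_{j\in J_a}q_j\qquad\text{for all }a,\label{rq}\\
 \frac1\mu=S_{\rm h}\frac1{1+S_{\rm h}^t\mu},\qquad\qquad \frac1\nu=S_{\rm v}^t\frac1{1+S_{\rm v}\nu}\label{mu}
\end{gather}
have unique positive solutions, and all components of $r,q,\mu,\nu$ are $\sim1$. Each $S_{aa}$ satisfies (C) with these $r,q$.
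\end{pro}

We equip the critical graph with the weights
\begin{equation}\label{weights}
 w_{ab}=\frac1N\sum_{i\in I_a,\,j\in J_b}r_is_{ij}q_j,\quad
 w_{oa}=\frac1N\sum_{j\in J_a}q_j(1+S_{\rm hs}^t\mu)_j,\quad
 w_{ao}=\frac1N\sum_{i\in I_a}r_i(1+S_{\rm sv}\nu)_i.
\end{equation}
They depend only on $S$ and are $\sim1$, so they always converge along subsequences. If $Ns_{ij}$ is a fixed constant on each block, they do not depend on $N$. We can now state the main result.

\begin{thm}[Hard edge universality for arbitrary patterns]\label{thm:main}
Assume (A), (B) and (D).
\begin{enumerate}[(i)]
\item With probability tending to one, the rank of $X$ is the number of rows of $X_{\rm h}$ plus the number of columns of $X_{\rm s}$ and $X_{\rm v}$.
\item If $L=0$, then $\lambda_1\ge c(1+\norm{X_{\rm hv}})^{-2}$ with probability tending to one.
\item If $L\ge1$, then along every sequence on which the weights \eqref{weights} converge,
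\[ \big(N^{L+1}\lambda_\alpha\big)_{\alpha\ge1}\Rightarrow(\zeta_\alpha)_{\alpha\ge1}, \]
where $\zeta$ is the hard edge process of the critical graph with the limiting weights.
\end{enumerate}
\end{thm}

If $\E|x_{ij}|^4\lesssim N^{-2}$, then $\E\norm{X_{\rm hv}}\lesssim1$ by \cite{La}, so (ii) describes a gap of order one. By Theorem~\ref{thm:limit}, the limit in (iii) is a multiple of the Bessel process if and only if $Z_{\rm s}$ is fully indecomposable. It is a multiple of $\xi^{(L)}$ if and only if the longest path is unique.

\begin{rem}
For the three patterns
\[ \begin{pmatrix}1&1&0\\0&1&1\\1&0&1\end{pmatrix},\qquad
 \begin{pmatrix}1&1&1\\0&1&1\\0&0&1\end{pmatrix},\qquad
 \begin{pmatrix}1&1&1\\0&1&0\\0&0&1\end{pmatrix}, \]
the eigenvalue $\lambda_1$ is of order $N^{-2}$, $N^{-4}$ and $N^{-3}$, respectively. Up to scale, the limits are the Bessel process, $\xi^{(3)}$, and the family in Theorem~\ref{thm:limit}(iv). Every hard edge process occurs as a limit: take for $Z$ the identity plus the adjacency matrix of the graph, and choose constant variances on the blocks to match \eqref{weights}. (For $L=1$ only the products $w_{oa}w_{ao}$ need to be matched.)
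\end{rem}

\section{The Dyson equation at zero}\label{sec:dyson}

\begin{proof}[Proof of Proposition~\ref{pro:dyson}]
By (B) and (D), $s_{ij}\sim1/N$ on the nonzero blocks. The matrix $S_{aa}$ is fully indecomposable because $Z_{aa}$ is. By the Sinkhorn--Knopp theorem \cite{SK}, it has a doubly stochastic scaling $(r_is_{ij}q_j)$, unique up to $(r,q)\mapsto(tr,q/t)$. This gives existence and uniqueness in \eqref{rq}.

The equation $1/q=S_{aa}^tr$ shows that the components of $q$ within one $N$-block are comparable. Suppose that $\max q/\min q\to\infty$ on $J_a$ along some sequence. After passing to a subsequence, there is a nonempty proper set $\mathcal B$ of column blocks such that $q/\max q$ is bounded below on $\mathcal B$ and tends to zero on the other blocks. Each row of the doubly stochastic matrix that neighbors $\mathcal B$ then has mass $1-o(1)$ in the columns of $\mathcal B$. There are at least $(|\mathcal B|+1)N$ such rows, whereas these columns have total mass $|\mathcal B|N$. This is a contradiction. Hence all components of $q$ are comparable, and \eqref{rq} gives $r,q\sim1$.

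The bipartite graph of $Z_{aa}$ is connected. For $\tilde S=rS_{aa}q$, all entries of the doubly stochastic matrix $(\tilde S\tilde S^t)^K$ are therefore at least $c/n_a$. Its norm on vectors with zero mean is then at most $1-c$. This proves (C).

A vector $\mu=e^x$ solves the first equation in \eqref{mu} if and only if $x$ is a critical point of
\begin{equation}\label{Psi}
 \Psi(x)=\sum_j\log\big(1+(S_{\rm h}^te^x)_j\big)-\sum_ix_i .
\end{equation}
With $\pi_{ij}=s_{ij}e^{x_i}/(1+S_{\rm h}^te^x)_j$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{hess}
 y^t\,\nabla^2\Psi(x)\,y\ge\sum_j\Big(1-\sum_i\pi_{ij}\Big)\sum_i\pi_{ij}y_i^2\ge c_\Lambda\norm y^2\qquad\text{if }\norm x_\infty\le\Lambda .
\end{equation}
Every set $I$ of rows of $S_{\rm h}$ has at least $(1+1/K)|I|$ neighbors. Applying this to the level sets $\{i:x_i>t\}$ and integrating over $t>0$, we get $\Psi(x)\ge K^{-1}\sum_i|x_i|-C_N$. So $\Psi$ has exactly one critical point.

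By \eqref{mu}, $\mu\gtrsim1$ and the components of $\mu$ within one block are comparable. If $\max\mu\to\infty$, define a nonempty set $\mathcal B$ of row blocks as above, with $\mu$ in place of $q$. Each column of $(\pi_{ij})$ that neighbors $\mathcal B$ has mass $1-o(1)$ in the rows of $\mathcal B$, while all row sums equal one. This again contradicts the count of neighbors. The argument for $\nu$ is the same.
\end{proof}

\section{Bessel universality}

\subsection{Quadratic forms and the Barrier lemma}

\begin{lem}\label{lem:quad}
Let $x$ range over random vectors of any dimension with independent centered components whose squared moduli obey a fixed uniform integrability bound. Let $Q$ range over deterministic matrices with $Q\ge0$ and $\tr Q\le1$. Then
\begin{enumerate}[(i)]
\item the variables $x^*Qx$ are uniformly integrable;
\item $\E|x^*Qx-\E x^*Qx|\to0$ uniformly as $\hs Q\to0$.
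\end{enumerate}
\end{lem}

\begin{proof}
Given $\delta\in(0,1)$, truncate and center to write $x=x'+x''$, where both vectors have independent centered components, $|x'_i|\le C_\delta$ and $\E|x_i''|^2\le\delta$. Then $\E x''^*Qx''\le\delta$, so $\E|x^*Qx-x'^*Qx'|\lesssim\sqrt\delta$ by Cauchy--Schwarz. Expanding the square gives $\operatorname{Var}(x'^*Qx')\lesssim C_\delta^4\hs Q^2$. Both claims follow.
\end{proof}

The next lemma is the key estimate. Its proof is given in the appendix.

\begin{lem}[Barrier lemma]\label{lem:barrier}
Assume (A) and (B). For all $\Lambda\ge1$ and $\eps>0$ there are $c>0$ and $n_0$ such that, for $n\ge n_0$ and every deterministic $m\in[\Lambda^{-1},\Lambda]^p$,
\[ \P\Big(XX^*\ge S\frac1{1+S^tm}-\frac1m-\eps\Big)\ge1-e^{-cn}. \]
\end{lem}

\subsection{Approximate null vectors}

In this and the next subsection, $Y$ is an $n\times n$ matrix satisfying (A), (B) and (C) with $r=q=1$, and $S$ denotes its variance matrix. Then $Y^*$ satisfies the same assumptions. We write $Y_J$ for the submatrix with columns in $J$, and $Y^{(J)}$ for $Y$ with these columns set to zero.

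\begin{lem}\label{lem:profile}
For every $\delta>0$ there are $c_\delta,C_\delta>0$ such that the following hold for fixed $k\ge0$ and all large $n$.
\begin{enumerate}[(i)]
\item For every deterministic $f\in[-1,1]^n$ and every $J$ with $|J|\le k$, with probability at least $1-e^{-c_\delta n}$,
\[ f\le\avg f+\delta+C_\delta\,Y^{(J)}Y^{(J)*}. \]
\item With probability at least $1-e^{-c_\delta n}$, we have $1_J\le\delta+C_\delta Y^*Y$ simultaneously for all $J$ with $|J|\le c_\delta n$.
\end{enumerate}
\end{lem}

\begin{proof}
By (C), the equation $(1-SS^t)h=f-\avg f$ has a solution with $\norm h\lesssim\sqrt n$. The entries of $SS^t$ are $O(1/n)$, so the equation itself gives $\norm h_\infty\lesssim1$. For small $\tau>0$ we take $m=\tau^{-2}(1+\tau h)$. Since $S$ is doubly stochastic,
\[ S\frac1{1+S^tm}-\frac1m=\tau^2\Big(S\frac1{1+\tau S^th+\tau^2}-\frac1{1+\tau h}\Big)=\tau^3\big(f-\avg f\big)+O(\tau^4). \]
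Setting $k$ columns of $S$ to zero changes the left-hand side by $O(k/n)$. Lemma~\ref{lem:barrier} with $\eps=\tau^4$ now proves (i), if $\tau$ is a small multiple of $\delta$.

For (ii), apply (i) to $Y^*$ with $k=0$, $f=1_J$ and $\delta/2$ in place of $\delta$. If $c\le\delta/2$ is small enough, there are at most $\exp(c_{\delta/2}n/2)$ sets of size at most $cn$. A union bound and a change of constants complete the proof.
\end{proof}

Fix $k$. We call a sequence of random $n\times k$ matrices $U$ with orthonormal columns \emph{isotropic} if
\begin{equation}\label{iso}
 U^*fU=\avg f\,\mathrm{Id}+o_\P(1)
\end{equation}
for every sequence of deterministic complex vectors with $\norm f_\infty\le1$. The convergence is then uniform in $f$, so \eqref{iso} also holds for bounded random $f$ independent of $U$. Applying \eqref{iso} to the indicators of a partition of $\{1,\dots,n\}$ into a large fixed number of nearly equal parts, we also get
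\begin{equation}\label{deloc}
 \max_i\norm{U^*e_i}=o_\P(1).
\end{equation}
By Lemma~\ref{lem:profile}(i), applied to $\pm\operatorname{Re}f$ and $\pm\operatorname{Im}f$, for deterministic $J$ of bounded size we have
\begin{equation}\label{crit}
 \norm{U^*Y^{(J)}}=o_\P(1)\quad\Longrightarrow\quad U\text{ is isotropic}.
\end{equation}

\subsection{The inverse matrix}

\begin{lem}\label{lem:gauss}
The decreasingly ordered singular values of $k^{-1/2}G_k^{-1}$, extended by zeros, converge in distribution in $\ell^2(\N)$ to $(\xi_\alpha^{-1/2})$.
\end{lem}

\begin{proof}
Only the tails need to be controlled. Let $G'$ be $G_k$ with $l\ge2$ rows deleted. By interlacing, the sum of the squares of all but the $l$ largest of these singular values is at most $k^{-1}\tr(G'G'^*)^{-1}$. The mean of this inverse Wishart trace is at most $1/(l-1)$.
\end{proof}

\begin{pro}\label{pro:inverse}
The matrix $Y$ is invertible with probability tending to one. Write $Y^{-1}=nV\hat DU^*$, where $U,V$ are unitary (orthogonal if $\beta=1$) and $\hat D$ is diagonal with decreasing positive entries. Then $\hat D\Rightarrow D$ in $\ell^2(\N)$. For each fixed $k$, the first $k$ columns of $U$ are isotropic, and so are those of $V$.
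\end{pro}

\begin{proof}
\emph{Step 1: Projection of $k$ columns.} Let $J=J_n$ be any deterministic set of size $k$. Choose an $n\times k$ matrix $U_J$ with orthonormal columns, depending only on $Y^{(J)}$, such that $U_J^*Y^{(J)}=0$. It is isotropic by \eqref{crit}. Given $Y^{(J)}$, the columns of $\hat G=\sqrt n\,U_J^*Y_J$ are independent. The one with index $j$ has covariance
\[ U_J^*\diag(ns_{1j},\dots,ns_{nj})U_J=\mathrm{Id}+o_\P(1), \]
and for $\beta=2$ its pseudo-covariance vanishes by (A). Lindeberg's condition holds in probability by (B) and \eqref{deloc}. Hence
\begin{equation}\label{clt}
 \hat G\Rightarrow G_k .
\end{equation}
As the sequence $J_n$ was arbitrary, the convergence is uniform in $J$.

\emph{Step 2: Invertibility.} Let $J_0$ be the set of columns of $Y$ that lie in the span of the other columns. By \eqref{clt} with $k=1$, we have $\E|J_0|=o(n)$. Lemma~\ref{lem:profile}(ii) shows that $1_{J_0}\le\frac12+CY^*Y$ with probability tending to one. Every null vector of $Y$ is supported in $J_0$, so on this event it vanishes. From now on we set $Y^{-1}=0$ when $Y$ is singular.

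\emph{Step 3: Large rows of the inverse.} Define
\[ \rho_j=n^{-1/2}(Y^{-1})^*e_j,\qquad W=\frac1n\sum_j\rho_j\rho_j^*=U\hat D^2U^*. \]
If $Y$ is invertible, the identity $U_J^*YY^{-1}=U_J^*$ shows that the rows of $Y^{-1}$ indexed by $J$ form the matrix $(U_J^*Y_J)^{-1}U_J^*$. Thus, uniformly in $J$,
\begin{equation}\label{gram}
 (\rho_j^*\rho_{j'})_{j,j'\in J}=(\hat G^*\hat G)^{-1}\Rightarrow(G_k^*G_k)^{-1}.
\end{equation}
Let $J(t)=\{j:\norm{\rho_j}^2>t\}$ and $\Delta(t)=n^{-1}\sum_{j\in J(t)}\norm{\rho_j}^2$. By \eqref{gram} with $k=1$, $\limsup_n\E|J(t)|/n\to0$ as $t\to\infty$. Fix $\delta>0$. With probability tending to one as $n\to\infty$ and then $t\to\infty$, Lemma~\ref{lem:profile}(ii) applies to $J(t)$ and gives
\[ \Delta(t)=n^{-2}\tr\,(Y^{-1})^*1_{J(t)}Y^{-1}\le\delta\tr W+C_\delta/n . \]
Since $\tr W\le t+\Delta(t)$, the choice $\delta=1/2$ shows that $\tr W$ is tight. As $\delta$ is arbitrary, it follows that
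\begin{equation}\label{ui}
 \lim_{t\to\infty}\limsup_{n\to\infty}\P(\Delta(t)>\eps)=0\qquad\text{for every }\eps>0.
\end{equation}

\emph{Step 4: Sampling.} Let $j_1,\dots,j_k$ be independent uniform indices, independent of $Y$, and put $W_k=k^{-1}\sum_l\rho_{j_l}\rho_{j_l}^*$. We bound the contribution of indices outside $J(t)$ by its variance and the remainder by its mean. This gives
\[ \E\big[\hs{W_k-W}+|\tr W_k-\tr W|\,\big|\,Y\big]\le\frac{2t}{\sqrt k}+4\Delta(t). \]
By \eqref{ui}, the eigenvalues and the trace of $W_k$ approximate those of $W$ in probability, as $n\to\infty$ and then $k\to\infty$. For fixed $k$ the indices are distinct with probability tending to one. So by \eqref{gram}, the nonzero eigenvalues of $W_k$ converge in distribution to those of $(kG_k^*G_k)^{-1}$. Together with Lemma~\ref{lem:gauss}, this shows that the eigenvalues and the trace of $W$ converge jointly to those of $D^2$. In particular the tail sums converge, and $\hat D\Rightarrow D$ in $\ell^2(\N)$.

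Finally, the $k$-th smallest singular value of $Y$ is $1/(n\hat D_{kk})=o_\P(1)$. Isotropy follows from \eqref{crit} with $J=\varnothing$, applied to $Y$ and to $Y^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bessel}]
Apply Proposition~\ref{pro:inverse} to $Y=r^{1/2}Xq^{1/2}$. We have $n^{-1}X^{-1}=q^{1/2}V\hat DU^*r^{1/2}$. Cutting off $\hat D$ after $k$ entries causes an error that vanishes in probability as $n\to\infty$ and then $k\to\infty$. By isotropy, the Gram matrices of the first $k$ columns of $q^{1/2}V$ and $r^{1/2}U$ are $\avg q\,\mathrm{Id}+o_\P(1)$ and $\avg r\,\mathrm{Id}+o_\P(1)$. The nonzero singular values of the truncated matrix are therefore $(\avg r\avg q)^{1/2}\hat D_{\alpha\alpha}+o_\P(1)$, $\alpha\le k$.
\end{proof}

\section{Arbitrary patterns}

\subsection{The rectangular parts}

\begin{lem}\label{lem:rect}
Assume (A), (B) and (D). With probability at least $1-e^{-cN}$ for large $N$, we have $X_{\rm h}X_{\rm h}^*\ge c$. The diagonal $g$ of $(X_{\rm h}X_{\rm h}^*)^{-1}$ satisfies $N^{-1}\norm{g-\mu}^2=o_\P(1)$. The same holds for $X_{\rm v}^*X_{\rm v}$ with $\nu$ in place of $\mu$.
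\end{lem}

\begin{proof}
We may assume that $X_{\rm h}$ has at least one row, and we drop the subscript h. For $m=2\mu$, equation \eqref{mu} and Proposition~\ref{pro:dyson} give
\[ S\frac1{1+S^tm}-\frac1m=S\frac1{(1+2S^t\mu)(2+2S^t\mu)}\gtrsim1 . \]
By Lemma~\ref{lem:barrier}, with exponentially high probability $XX^*\ge c$ and also $XX^*-x_jx_j^*\ge c$ for every column $x_j$. We work on this event.

Let $\Pi$ be the orthogonal projection onto $\ker X$. Let $\Pi^{(i)}$ be the corresponding projection after the $i$-th row $y_i$ is deleted; it differs from $\Pi$ by a projection of rank one. The Schur complement and Sherman--Morrison formulas read
\[ \frac1{g_i}=y_i\Pi^{(i)}y_i^*,\qquad \Pi_{jj}=\frac1{1+x_j^*(XX^*-x_jx_j^*)^{-1}x_j}. \]
The last inverse differs from $(XX^*)^{-1}$ by a matrix of rank one and bounded norm. Lemma~\ref{lem:quad}(ii), applied conditionally on the other rows or columns, gives, uniformly in $i$ and $j$,
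\[ \frac1{g_i}=\sum_js_{ij}\Pi_{jj}+o_\P(1),\qquad \Pi_{jj}=\frac1{1+(S^tg)_j}+o_\P(1). \]
The errors in the second formula are bounded, so they can be averaged over $j$. Define $\tilde g$ by $1/\tilde g=S(1+S^tg)^{-1}$. Since $0<g\lesssim1$, we have $\tilde g\sim1$, and we obtain $N^{-1}\norm{g-\tilde g}^2=o_\P(1)$. Consequently the gradient $\nabla\Psi(\log\tilde g)=\tilde g\,S(1+S^t\tilde g)^{-1}-1$ of \eqref{Psi} has norm $\sqrt N\,o_\P(1)$. As $\nabla\Psi(\log\mu)=0$, the convexity bound \eqref{hess} gives $N^{-1}\norm{\tilde g-\mu}^2=o_\P(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Step 1: The pseudoinverse.} Put $Y=r^{1/2}X_{\rm s}q^{1/2}$. By Proposition~\ref{pro:dyson}, we can apply Proposition~\ref{pro:inverse} to each diagonal block and write $Y_{aa}^{-1}=n_aV_a\hat D_aU_a^*$. With probability tending to one, all these inverses exist and the lower bounds of Lemma~\ref{lem:rect} hold. Denote Moore--Penrose inverses by a superscript $+$. On this event $X_{\rm h}X_{\rm h}^+$ and $X_{\rm v}^+X_{\rm v}$ are identity matrices, and
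\begin{equation}\label{pinv}
 X^+=\mathcal LX_{\rm s}^{-1}\mathcal R+\mathcal E,
\end{equation}
where
\[ \mathcal L=\begin{pmatrix}-X_{\rm h}^+X_{\rm hs}\\ \mathrm{Id}\\0\end{pmatrix},\qquad
 \mathcal R=\begin{pmatrix}0&\mathrm{Id}&-X_{\rm sv}X_{\rm v}^+\end{pmatrix},\qquad
 \mathcal E=\begin{pmatrix}X_{\rm h}^+&0&-X_{\rm h}^+X_{\rm hv}X_{\rm v}^+\\0&0&0\\0&0&X_{\rm v}^+\end{pmatrix}. \]
Indeed, the two products of $X$ with the right-hand side of \eqref{pinv} are the orthogonal projections $\diag(\mathrm{Id},\mathrm{Id},X_{\rm v}X_{\rm v}^+)$ and $\diag(X_{\rm h}^+X_{\rm h},\mathrm{Id},\mathrm{Id})$, and the Moore--Penrose identities follow. The ranks of these projections give (i). The nonzero singular values of $X^+$ are the numbers $\lambda_\alpha^{-1/2}$. If $L=0$, then $X^+=\mathcal E$, which gives (ii).

Let $L\ge1$ from now on. Whenever one of $Y_{aa}$, $X_{\rm h}$, $X_{\rm v}$ violates the property required above, we replace the corresponding $\hat D_a$, $X_{\rm h}^+$ or $X_{\rm v}^+$ by zero. This preserves independence between blocks. Then $\E\hs{\mathcal E}^2\lesssim N$, so $N^{-(L+1)/2}\mathcal E$ is negligible.

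\emph{Step 2: Expansion along paths.} Let $\mathcal L_a$ consist of the columns of $\mathcal L$ in $J_a$, and $\mathcal R_a$ of the rows of $\mathcal R$ in $I_a$. Define
\[ A_a=\sqrt{\frac{n_a}N}\,\mathcal L_aq^{1/2}V_a,\qquad B_a=\sqrt{\frac{n_a}N}\,\mathcal R_a^*r^{1/2}U_a,\qquad
 \hat\Gamma_{ab}=-\sqrt{\frac{n_an_b}N}\,U_a^*Y_{ab}V_b . \]
The Neumann series for the block triangular matrix $Y$ terminates, and it gives
\begin{equation}\label{paths}
 \mathcal LX_{\rm s}^{-1}\mathcal R=\sum_{l=1}^LN^{(l+1)/2}\sum_{a_1\to\dots\to a_l}
 A_{a_1}\hat D_{a_1}\hat\Gamma_{a_1a_2}\hat D_{a_2}\cdots\hat D_{a_l}B_{a_l}^* .
\end{equation}
Let $\mathcal F$ be the $\sigma$-field generated by $X_{\rm h}$, $X_{\rm v}$ and all $Y_{aa}$. Any block $X'$ of $X$ satisfies $\E\hs{PX'Q}^2\lesssim N^{-1}\hs P^2\hs Q^2$ for deterministic $P,Q$. The off-diagonal blocks occurring in one term of \eqref{paths} are independent of each other and of $\mathcal F$. We integrate them out one at a time and use $\hs{X_{\rm h}^+}^2+\hs{X_{\rm v}^+}^2\lesssim N$. For any $\mathcal F$-measurable matrices $E_1,\dots,E_l$, this gives
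\begin{equation}\label{moment}
 \E\big[\hs{A_{a_1}E_1\hat\Gamma_{a_1a_2}E_2\cdots E_lB_{a_l}^*}^2\,\big|\,\mathcal F\big]\lesssim\hs{E_1}^2\cdots\hs{E_l}^2 .
\end{equation}
Let $\hat T^{(k)}$ be the inner sum in \eqref{paths} for $l=L$, with each $\hat D_a$ cut off after $k$ entries. Since $\hat D_a\Rightarrow D$ in $\ell^2(\N)$, the bound \eqref{moment} controls both the shorter paths and the cutoff. Hence
\begin{equation}\label{approx}
 \lim_{k\to\infty}\limsup_{N\to\infty}\P\big(\hs{N^{-(L+1)/2}X^+-\hat T^{(k)}}>\eps\big)=0\qquad\text{for every }\eps>0.
\end{equation}

\emph{Step 3: The couplings.} Fix $k$ and an edge $a\to b$ of the critical graph. Let $u,u'$ be among the first $k$ columns of $U_a$, and $v,v'$ among those of $V_b$. Given $\mathcal F$, the covariance of the corresponding two entries of $\hat\Gamma_{ab}$ is
\[ \frac{n_an_b}{N^2}\sum_{j\in J_b}f_j\,v_j\overline{v'_j},\qquad f_j=N\sum_{i\in I_a}r_is_{ij}q_j\,\overline{u_i}\,u'_i . \]
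The vector $f$ is bounded and independent of $V_b$. By isotropy of $V_b$, the sum over $j$ equals $(v'^*v)\avg f+o_\P(1)$. By isotropy of $U_a$,
\[ \avg f=\frac{N^2}{n_an_b}\,w_{ab}\,(u^*u')+o_\P(1). \]
So the covariance is $w_{ab}(u^*u')(v'^*v)+o_\P(1)$. For $\beta=2$ the pseudo-covariances vanish, and Lindeberg's condition follows from (B) and \eqref{deloc}. Different edges are conditionally independent. Therefore the joint conditional law of the $k\times k$ corners of the $\hat\Gamma_{ab}$ converges in probability to the law of the corners of the $\sqrt{w_{ab}}\,\Gamma_{ab}$. The $\hat D_a$ are $\mathcal F$-measurable and mutually independent. Hence all the corners of the $\hat D_a$ and $\hat\Gamma_{ab}$ converge jointly, with independent limits.

\emph{Step 4: The end factors.} Consider the vectors $\sqrt{n_a/N}\,q^{1/2}V_ae_\alpha$ for $a\in\cV_1$ and $\alpha\le k$, extended by zero outside $J_a$. Let $y$ be a linear combination of them with fixed coefficients $\gamma_{a\alpha}$. Given $\mathcal F$, the components of $\sqrt NX_{\rm hs}y$ are independent and centered, and their squared moduli are uniformly integrable by Lemma~\ref{lem:quad}(i). We use Lemma~\ref{lem:quad}(ii), with $Q$ a constant multiple of $(NX_{\rm h}X_{\rm h}^*)^{-1}$, to get
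\[ \norm{\mathcal Ly}^2=\sum_j(1+S_{\rm hs}^tg)_j|y_j|^2+o_\P(1). \]
Lemma~\ref{lem:rect} gives $\norm{S_{\rm hs}^t(g-\mu)}_\infty=o_\P(1)$. By isotropy and \eqref{weights}, it follows that
\[ \norm{\mathcal Ly}^2=\sum_{a,\alpha}w_{oa}|\gamma_{a\alpha}|^2+o_\P(1). \]
By polarization, the Gram matrix of the vectors $A_ae_\alpha$ converges in probability to the diagonal matrix with entries $w_{oa}$. In the same way, the Gram matrix of the vectors $B_ae_\alpha$, $a\in\cV_L$, $\alpha\le k$, converges to the diagonal matrix with entries $w_{ao}$.

The singular values of $\hat T^{(k)}$ are continuous functions of these two Gram matrices and of the corners in Step 3. They therefore converge in distribution to those of $T^{(k)}$. Singular values are Lipschitz in the Hilbert--Schmidt norm, so \eqref{approx} and $T^{(k)}\to T$ yield
\[ \big((N^{L+1}\lambda_\alpha)^{-1/2}\big)_{\alpha\ge1}\Rightarrow(\zeta_\alpha^{-1/2})_{\alpha\ge1}. \]
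All the limiting singular values are positive by Theorem~\ref{thm:limit}(i), whose proof below does not use the present theorem. This proves (iii).\qed

\subsection{Proof of Theorem~\ref{thm:limit}}

\emph{Part (i).} Let $g$ be an $\N\times k$ standard Gaussian matrix independent of $D$. We claim that
\begin{equation}\label{wishart}
 g^*D^2g\quad\text{has the law of}\quad(G_kG_k^*)^{-1}.
\end{equation}
By Lemma~\ref{lem:gauss} and rotation invariance, the left-hand side is the limit in distribution of $g_n^*(nG_nG_n^*)^{-1}g_n$, where $g_n$ is an independent $n\times k$ Gaussian matrix. We have $g_n^*g_n/n\to\mathrm{Id}$. The compression of $(G_nG_n^*)^{-1}$ to any fixed $k$-dimensional subspace has the law of $(G_kG_k^*)^{-1}$, by the Schur complement formula. This proves \eqref{wishart}.

Now let $g=(g_a)_{a\in\cV_L}$ consist of such Gaussian matrices, independent of each other and of the variables in \eqref{T}. Define
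\[ F_a=\sqrt{w_{ao}}\,D_ag_a\quad(a\in\cV_L),\qquad F_a=D_a\sum_{b:a\to b}\sqrt{w_{ab}}\,\Gamma_{ab}F_b\quad(a\notin\cV_L). \]
Then $(Tg)_a=\sqrt{w_{oa}}F_a$ for $a\in\cV_1$. Condition on the layers after $\cV_l$. For $a\in\cV_l$, the sums over $b$ are then independent, and each has the law of a standard Gaussian matrix multiplied on the right by $(\sum_bw_{ab}F_b^*F_b)^{1/2}$. By \eqref{wishart} and induction, $(F_a^*F_a)_{a\in\cV}$ has the law of $(z_a)_{a\in\cV}$ in \eqref{polymer}. Hence $(Tg)^*Tg$ has the law of $\cZ_k$. This matrix is positive definite, so $T$ has rank at least $k$, for every $k$. Integrating out $g$ gives \eqref{laplace}.

Formula \eqref{laplace} gives all joint moments of the variables $\prod_\alpha(1+t/\zeta_\alpha)^{-\beta/2}\in(0,1]$, $t\ge0$. These determine the law of the entire function $\prod_\alpha(1+t/\zeta_\alpha)$, and hence that of its zeros.

\medskip\emph{Part (ii).} We use \eqref{laplace} with $k=2/\beta$ and all $t_l=t$. The cone of positive definite $k\times k$ matrices (real for $\beta=1$) has dimension $2k-1$. Let $\mathrm dz$ be its measure invariant under congruence and inversion. For this $k$, the Wishart density shows that, given the later layers, $z_a$ has density proportional to
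\[ \det(h_az_a^{-1})\exp\Big(-\frac\beta2\tr h_az_a^{-1}\Big) \]
with respect to $\mathrm dz_a$. Put $t=s^{L+1}$ and replace $z_a$ by $s^{l-L-1}z_a$ for $a\in\cV_l$. The expectation in \eqref{asym} becomes
\begin{equation}\label{integral}
 Cs^{k|\cV|}\int e^{-\beta s\Phi(z)/2}\prod_{a\in\cV}\det(h_az_a^{-1})\,\mathrm dz_a,\qquad
 \Phi(z)=\sum_{a\to b}w_{ab}\tr z_bz_a^{-1}.
\end{equation}
Here the sum includes the edges $o\to\cV_1$ and $\cV_L\to o$, and $z_o=\mathrm{Id}$.

Since every vertex lies on a cycle through $o$, the function $\Phi$ is proper. Let $z^*$ minimize it among families of scalar matrices, and put $\phi_{ab}=w_{ab}z_b^*/z_a^*>0$. Stationarity says that the incoming and outgoing sums of $\phi$ agree at each vertex of $\cV$. Writing $z_a=z_a^*y_a$, we therefore have
\[ \Phi=\sum_{a\to b}\phi_{ab}\big(\tr y_by_a^{-1}-\log\det y_by_a^{-1}\big). \]
Each bracket is at least $k$, with equality only for $y_a=y_b$. Near the identity it exceeds $k$ by an amount comparable to $\hs{y_a-y_b}^2$. As $y_o=\mathrm{Id}$, the function $\Phi$ has a unique minimum, which is nondegenerate and has a positive value. The product of determinants in \eqref{integral} is positive and bounded by a power of $\Phi$. By Laplace's method, \eqref{integral} is comparable to
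\[ s^{k|\cV|-(2k-1)|\cV|/2}e^{-\gamma s}=s^{|\cV|/2}e^{-\gamma s},\qquad\gamma=\tfrac\beta2\min\Phi . \]
This proves \eqref{asym}. Multiplying $\zeta$ by a constant changes only $\gamma$ and the $O(1)$ term.

\medskip\emph{Part (iii).} By rotation invariance, the singular values of $k^{-1/2}P_k^{-1}$ have the law of those of
\[ \hat D_1(\sqrt k\,O_1)\hat D_2\cdots(\sqrt k\,O_{L-1})\hat D_L . \]
Here the $O_l$ are Haar distributed, the $\hat D_l$ are distributed as the singular values in Lemma~\ref{lem:gauss}, and all factors are independent. Fixed corners of $\sqrt k\,O_l$ converge to standard Gaussian matrices, and $\E\hs{P\sqrt k\,O_lQ}^2=\hs P^2\hs Q^2$. The truncation used for \eqref{approx} therefore shows that the singular values converge to those of $D_1\Gamma_{12}D_2\cdots D_L$. This proves the first claim. A layered graph that is not a single path has $|\cV|>L$, so the second claim follows from (ii).

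\medskip\emph{Part (iv).} By \eqref{laplace}, the law of $\zeta$ determines the law of $\cZ_1=H_\theta/\Omega_1$. Here $H_\theta=1/\Omega_2+\theta/\Omega_3$, and the $\Omega_a$ are independent standard exponential variables. The characteristic function of $\log\Omega_1$ is a value of the gamma function and never vanishes. So the law of $H_\theta$ is determined as well. As $t\to\infty$,
\[ t\,\P(H_\theta>t)\to1+\theta,\qquad t^{-1/2}\log\E e^{-tH_\theta}\to-2(1+\sqrt\theta). \]
Thus $(1+\sqrt\theta)^2/(1+\theta)$ can be recovered from the law of any multiple of $\zeta$. This quantity is strictly increasing on $(0,1]$.\qed

\appendix
\section{Appendix: Proof of the Barrier lemma}

We may assume $\eps\le1$. It suffices to prove the inequality with $C\eps$ in place of $\eps$, where $C$ may depend on $\Lambda$ but not on $\eps$. Let $x_1,\dots,x_n$ be the columns of $X$, and put
\[ \Sigma_j=n\,\E x_jx_j^*,\qquad t_j=(S^tm)_j,\qquad \theta_j=\frac1{1+t_j+2\eps}. \]
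The matrices $\Sigma_j$ are diagonal and bounded. We construct positive definite matrices $M_j$ with inverses $R_j$, starting from $R_0=m$. Note that $\tr\Sigma_jR_0=nt_j$. Step $j$ is called \emph{active} if
\begin{equation}\label{active}
 \tr R_{j-1}^2\le\eps^{-2}n\qquad\text{and}\qquad\tr\Sigma_jR_{j-1}\le n(t_j+\eps).
\end{equation}
We set
\begin{equation}\label{update}
 M_j=M_{j-1}+\frac\eps n+\mathbf 1(j\text{ active})\Big(x_jx_j^*-\frac{\theta_j}n\Sigma_j\Big).
\end{equation}
In an inactive step, $M_j>0$ and $R_j\le R_{j-1}$.

\medskip\noindent\textbf{An active step.} Condition on $x_1,\dots,x_{j-1}$. The matrix $M'=M_{j-1}+(\eps-\theta_j\Sigma_j)/n$ does not depend on $x_j$. Since $\norm{R_{j-1}}\le\sqrt n/\eps$, it lies between $(1-o(1))M_{j-1}$ and $(1+o(1))M_{j-1}$. In particular $M_j\ge M'>0$, and $R'=(M')^{-1}$ satisfies \eqref{active} up to factors $1+o(1)$. Lemma~\ref{lem:quad}(ii), applied to a constant multiple of $R'/n$, shows that the event
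\[ \Xi=\{x_j^*R'x_j\le t_j+2\eps\} \]
has conditional probability $1-o(1)$, uniformly in the past.

Convexity of the matrix inverse gives $R'-R_{j-1}\le R'(M_{j-1}-M')R'$. Combined with the Sherman--Morrison formula, this yields
\begin{equation}\label{increment}
 R_j-R_{j-1}\le\frac1nR'\Big(\theta_j\Sigma_j-\eps-\frac{n\,x_jx_j^*}{1+x_j^*R'x_j}\Big)R'.
\end{equation}
Let $F$ be any nonzero matrix among $\mathrm{Id},\Sigma_1,\dots,\Sigma_n$. Write $R'FR'=n\kappa Q$ with $\tr Q=1$. Then $0<\kappa\lesssim\eps^{-2}$. For any $H>0$, \eqref{increment} implies
\[ \tr F(R_j-R_{j-1})\le\kappa\chi,\qquad
 \chi=\theta_j\tr Q\Sigma_j-\eps-\theta_j\min\{n\,x_j^*Qx_j,H\}\,\mathbf 1(\Xi). \]
The variable $n\,x_j^*Qx_j$ has conditional mean $\tr Q\Sigma_j$ and is uniformly integrable by Lemma~\ref{lem:quad}(i). We can therefore fix $H$, independent of $n$, so that the conditional mean of $\chi$ is at most $-\eps/2$ for large $n$. Also $|\chi|\le C+H$. For a sufficiently small constant $\lambda>0$, the conditional mean of $e^{\lambda\kappa\chi}$ is then at most
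\[ 1-\lambda\kappa\eps/2+\lambda^2\kappa^2(C+H)^2\le1 . \]
Hence $\exp(\lambda\tr FR_j)$, $j=0,\dots,n$, is a supermartingale.

\medskip\noindent\textbf{The number of inactive steps.} Take $F=\Sigma_j$ and apply Markov's inequality at time $j-1$. This shows that the second condition in \eqref{active} holds for all $j$, except with probability at most $ne^{-\lambda\eps n}$. If the first condition fails at step $j$, then
\[ \tr R_{j-1}-\tr R_j=\tr\frac{\eps R_{j-1}^2}{n+\eps R_{j-1}}
 \ge\frac{\eps\tr R_{j-1}^2}{n+\eps(\tr R_{j-1}^2)^{1/2}}\ge\frac1{2\eps}. \]
Let $k_j$ be the number of such failures up to time $j$. Then $\exp(\lambda\tr R_j+\lambda k_j/(2\eps))$ is also a supermartingale. Except with probability $e^{-\lambda n}$, we thus have $k_n\le2\eps(\tr R_0+n)\le C\eps n$.

\medskip\noindent\textbf{Conclusion.} With probability at least $1-e^{-cn}$, at most $C\eps n$ steps are inactive. We sum \eqref{update} over $j$, use $|\theta_j-(1+t_j)^{-1}|\le2\eps$, and obtain
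\[ 0<M_n\le\frac1m+XX^*-\frac1n\sum_{j=1}^n\frac{\Sigma_j}{1+t_j}+C\eps
 =\frac1m+XX^*-S\frac1{1+S^tm}+C\eps . \]
This proves Lemma~\ref{lem:barrier}.\qed

\begin{thebibliography}{99}\small
\bibitem{AMW} M.~Adler, P.~van Moerbeke, and D.~Wang, \emph{Random matrix minor processes related to percolation theory}, Random Matrices Theory Appl. \textbf{2} (2013).
\bibitem{Al} J.~Alt, \emph{Singularities of the density of states of random Gram matrices}, Electron. Commun. Probab. \textbf{22} (2017).
\bibitem{AEK} J.~Alt, L.~Erd\H os, and T.~Kr\"uger, \emph{Local law for random Gram matrices}, Electron. J. Probab. \textbf{22} (2017).
\bibitem{ABO} J.~Arista, E.~Bisi, and N.~O'Connell, \emph{Matrix Whittaker processes}, Probab. Theory Related Fields \textbf{187} (2023).
\bibitem{BSS} J.~Batson, D.~Spielman, and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012).
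\bibitem{CT} D.~Chafa\"i and K.~Tikhomirov, \emph{On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence}, Probab. Theory Related Fields \textbf{170} (2018).
\bibitem{CL} Z.~Che and P.~Lopatto, \emph{Universality of the least singular value for sparse random matrices}, Electron. J. Probab. \textbf{24} (2019).
\bibitem{Co} N.~Cook, \emph{Lower bounds for the smallest singular value of structured random matrices}, Ann. Probab. \textbf{46} (2018).
\bibitem{DY} X.~Ding and F.~Yang, \emph{Tracy--Widom distribution for heterogeneous Gram matrices with applications in signal detection}, IEEE Trans. Inform. Theory \textbf{68} (2022).
\bibitem{DM} A.~L. Dulmage and N.~S. Mendelsohn, \emph{Coverings of bipartite graphs}, Canad. J. Math. \textbf{10} (1958).
\bibitem{EK} M.~Ebke and T.~Kr\"uger, \emph{Universal scaling limits at the spectral singularity of structured random matrices}, arXiv:2511.19308.
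\bibitem{Ed} A.~Edelman, \emph{Eigenvalues and condition numbers of random matrices}, SIAM J. Matrix Anal. Appl. \textbf{9} (1988).
\bibitem{Fo} P.~J. Forrester, \emph{The spectrum edge of random matrix ensembles}, Nuclear Phys. B \textbf{402} (1993).
\bibitem{HLN} W.~Hachem, P.~Loubaton, and J.~Najim, \emph{Deterministic equivalents for certain functionals of large random matrices}, Ann. Appl. Probab. \textbf{17} (2007).
\bibitem{Ko} O.~Kolupaiev, \emph{Anomalous singularity of the solution of the vector Dyson equation}, preprint, 2021.
\bibitem{KR} T.~Kr\"uger and D.~Renfrew, \emph{Singularity degree of structured random matrices}, arXiv:2108.08811.
\bibitem{KZ} A.~B.~J. Kuijlaars and L.~Zhang, \emph{Singular values of products of Ginibre random matrices, multiple orthogonal polynomials and hard edge scaling limits}, Comm. Math. Phys. \textbf{332} (2014).
\bibitem{La} R.~Lata\l a, \emph{Some estimates of norms of random matrices}, Proc. Amer. Math. Soc. \textbf{133} (2005).
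\bibitem{LTV} G.~Livshyts, K.~Tikhomirov, and R.~Vershynin, \emph{The smallest singular value of inhomogeneous square random matrices}, Ann. Probab. \textbf{49} (2021).
\bibitem{PF} A.~Pothen and C.-J. Fan, \emph{Computing the block triangular form of a sparse matrix}, ACM Trans. Math. Software \textbf{16} (1990).
\bibitem{RR} J.~A. Ram\'irez and B.~Rider, \emph{Diffusion at the random matrix hard edge}, Comm. Math. Phys. \textbf{288} (2009).
\bibitem{RV} M.~Rudelson and R.~Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008).
\bibitem{RZ} M.~Rudelson and O.~Zeitouni, \emph{Singular values of Gaussian matrices and permanent estimators}, Random Structures Algorithms \textbf{48} (2016).
\bibitem{Se} T.~Sepp\"al\"ainen, \emph{Scaling for a one-dimensional directed polymer with boundary conditions}, Ann. Probab. \textbf{40} (2012).
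\bibitem{SK} R.~Sinkhorn and P.~Knopp, \emph{Concerning nonnegative matrices and doubly stochastic matrices}, Pacific J. Math. \textbf{21} (1967).
\bibitem{SV} N.~Srivastava and R.~Vershynin, \emph{Covariance estimation for distributions with $2+\eps$ moments}, Ann. Probab. \textbf{41} (2013).
\bibitem{TV} T.~Tao and V.~Vu, \emph{Random matrices: the distribution of the smallest singular values}, Geom. Funct. Anal. \textbf{20} (2010).
\bibitem{Wa} H.~Wang, \emph{Optimal smoothed analysis and quantitative universality for the smallest singular value of random matrices}, arXiv:2211.03975.
\end{thebibliography}

\end{document}
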